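\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{rem}[subsection]{Remark}
\theoremstyle{definition}
\newtheorem{Def}[subsection]{Definition}
\newtheorem{Not}[subsection]{Notation}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\AAA}{{\mathcal A}}
\newcommand{\PPP}{{\mathcal P}}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\HC}{HC}
\numberwithin{equation}{section}

\title{Weights of generators of rings of Siegel modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the ring of Siegel modular forms for any subgroup of finite index in $Sp(2g,\ZZ)$ is generated in weights at most $\exp((2\sqrt2+o(1))\sqrt{g\log g})$. For the full modular group one needs weights of size at least $\exp((\sqrt2-o(1))\sqrt{g\log g})$, so the bound is optimal up to the constant in the exponent. The proof rests on a lower bound for the degrees of all subvarieties of the Satake compactification.
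\end{abstract}

\maketitle

\section{Generators of rings of Siegel modular forms}

\begin{Def}
Let $\HH_g$ be the Siegel upper half space, and let $\Gamma$ be a subgroup of finite index in $\Gamma_g=Sp(2g,\ZZ)$. Put $j(\gamma,\tau)=\det(C\tau+D)$, where $C,D$ are the lower blocks of $\gamma$. Let $M_k(\Gamma)$ be the space of modular forms of weight $k$, so that $F(\gamma\tau)=j(\gamma,\tau)^kF(\tau)$ for $\gamma\in\Gamma$. We denote by $w(\Gamma)$ the least $w$ such that the $\CC$-algebra $\bigoplus_k M_k(\Gamma)$ is generated by forms of weight at most $w$.
\end{Def}

\begin{Not}
Throughout, $g\geq3$ and $n=g(g+1)/2$. Let $E$ be the largest order of an element of finite order in $GL(2g,\ZZ)$, or equivalently in $GL(2g,\QQ)$. By \cite{LN},
$$\log E\sim\sqrt{2g\log g}.$$
All constants implied by $O(\ )$ are absolute. In particular, $g^{O(1)}$ stands for a quantity bounded by a fixed power of $g$.
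\end{Not}

We first collect some facts on the Satake compactification, for which we refer to \cite{Fr} and \cite[Ch.~V]{FC}.

\medskip
1) Let $\AAA_h=\Gamma_h\backslash\HH_h$ and let $X=\AAA_g\sqcup\dots\sqcup\AAA_0$ be the Satake compactification of $\AAA_g$. Let $Y$ be the one for the principal congruence subgroup $\Gamma_g(\ell)$, $\ell\geq3$. Unless stated otherwise, $\ell=3$. The variety $Y$ is normal and projective of dimension $n$, and it carries an ample line bundle $\lambda$ with $H^0(Y,\lambda^k)=M_k(\Gamma_g(\ell))$. The group $G=\Gamma_g/\Gamma_g(\ell)$ acts on $Y$ and $\lambda$, with quotient map $\pi:Y\to X$. We regard $\lambda$ also as an ample $\QQ$-line bundle on $X$. The closure of $\AAA_h$ in $X$ is the Satake compactification of $\AAA_h$, compatibly with $\lambda$.

\medskip
2) Since $g\geq3$, the map $\pi$ is \'etale in codimension one, and the canonical class of both $Y$ and $X$ is $(g+1)\lambda$. Both varieties are log canonical (\cite{Mu}, \cite{Al}).

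\medskip
3) For $x\in X$, the stabilizer in $G$ of a point $y\in\pi^{-1}(x)$ acts on the fibre $\lambda_y$ by a character. Let $m(x)$ be its order. A form in $M_k(\Gamma_g)$ vanishes at $x$ unless $m(x)$ divides $k$. If $x$ is the class of $\tau\in\HH_h$, the square of the character takes the same values as $j(\cdot,\tau)^2$ on the finite stabilizer of $\tau$ in $\Gamma_h$. Hence $m(x)\leq2E$.

\medskip
4) Every sequence in Siegel's fundamental domain in $\HH_h$ has a subsequence $\tau_\nu$, which we call \emph{standard}, of the following kind. For some $h'\leq h$ the upper left $h'\times h'$ blocks $\tau'_\nu$ converge to a point $\tau'\in\HH_{h'}$, and the last $h-h'$ diagonal entries of $\im\tau_\nu$ tend to infinity. Then the last $h-h'$ diagonal entries of $(\im\tau_\nu)^{-1}$ tend to $0$, and $\det\im\tau_\nu\to\infty$ if $h'<h$. For every modular form $F$ of degree $h$ one has $F(\tau_\nu)\to(\Phi^{h-h'}F)(\tau')$, where $\Phi$ is the Siegel operator.

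\medskip
Generators for the full modular group were found by Igusa \cite{I1} in degree two and by Tsuyumine \cite{Ts} in degree three, see also \cite{LR}. To our knowledge none are known in higher degree. In degree one, bounds for the weights which do not depend on the level are given in \cite{Ru} and \cite{VZ}. For general $g$, the best bound we know of comes from theta constants \cite{I2}. The elementary symmetric functions of the eighth powers of the even theta constants have no common zero on $X$, and Lemma \ref{koszul} below then gives $w(\Gamma)=O(g^24^g)$. The true growth is much slower.

\begin{thm}\label{main}
For every subgroup $\Gamma$ of finite index in $\Gamma_g$ one has
$$w(\Gamma)\leq g^{O(1)}E^2.$$
Moreover $w(\Gamma_g)\geq E^{1-o(1)}$. In particular, as $g\to\infty$,
$$(\sqrt2-o(1))\sqrt{g\log g}\ \leq\ \log w(\Gamma_g)\ \leq\ (2\sqrt2+o(1))\sqrt{g\log g}.$$
\end{thm}

We derive the theorem from three lemmata. The first gives the lower bound.

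\begin{lem}\label{lower}
One has $\log w(\Gamma_g)\geq(1-o(1))\sqrt{2g\log g}$.
\end{lem}

{\it Proof}: For an odd prime $p$, the curve $y^2=x^p-1$ has the automorphism $x\mapsto\zeta x$, where $\zeta=e^{2\pi i/p}$. It multiplies the holomorphic differentials $x^{a-1}dx/y$, $1\leq a\leq(p-1)/2$, by $\zeta^a$. Its determinant $\zeta^{(p^2-1)/8}$ has order $p$.

Let $t$ be the largest prime for which the sum of $(p-1)/2$ over the odd primes $p\leq t$ is at most $g$. Let $\tau\in\HH_g$ represent the product of the corresponding Jacobians and a suitable number of elliptic curves. A form which does not vanish at $\tau$ has weight divisible by the product of these primes. Every set of homogeneous generators contains such a form of positive weight, because $\lambda$ is ample. By the prime number theorem $t\sim\sqrt{2g\log g}$, and the logarithm of the product is asymptotic to $t$. $\hfill\square$

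\medskip
The second lemma is an analogue of Macaulay's theorem on forms without common zero \cite{Ma}. We prove it by the usual Koszul argument, cf.\ \cite[App.~B]{La}.

\begin{lem}\label{koszul}
Suppose that the forms for $\Gamma_g$ of positive weight at most $\sigma$ have no common zero on $X$. Then $w(\Gamma)\leq g+1+(n+1)\sigma$ for every $\Gamma$ of finite index.
\end{lem}

{\it Proof}: Choose such forms $F_1,\dots,F_l$ without common zero, of weights $k_1,\dots,k_l$. By \cite{BMS} we may choose $\ell\geq3$ with $\Gamma_g(\ell)\subset\Gamma$. On $Y$ we have the exact Koszul complex
$$\cdots\to\mathcal E_2\to\mathcal E_1\to\lambda^k\to0,\qquad
\mathcal E_p=\bigoplus_{i_1<\dots<i_p}\lambda^{k-k_{i_1}-\dots-k_{i_p}}.$$
Kodaira vanishing for log canonical varieties (\cite{Am}, \cite{F2}) gives $H^p(Y,\lambda^a)=0$ for $p>0$ and $a>g+1$. If $k>g+1+(n+1)\sigma$, it follows that $H^p(Y,\mathcal E_{p+1})=0$ for $1\leq p\leq n$. So $H^0(Y,\mathcal E_1)\to H^0(Y,\lambda^k)$ is surjective. Averaging over $\Gamma/\Gamma_g(\ell)$, we get $M_k(\Gamma)=\sum_iF_iM_{k-k_i}(\Gamma)$. $\hfill\square$

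\medskip
The third lemma says that, from a certain weight on, the only common zeros are those forced by 3).

\begin{lem}\label{free}
There is a positive integer $k_0\leq g^{O(1)}E^2$ with the following property. For $k\geq k_0$ and $x\in X$, some form in $M_k(\Gamma_g)$ is non-zero at $x$ if and only if $m(x)$ divides $k$.
\end{lem}

Since $m(x)\leq2E$, Lemma \ref{koszul} applies with $\sigma=k_0+2E$, and Theorem \ref{main} follows. Lemma \ref{free} will be deduced in section 4 from the next estimate.

\begin{prop}\label{degree}
Every irreducible subvariety $Z\subset X$ of dimension $d>0$ satisfies
$$(\lambda^d\cdot Z)^{1/d}\geq\frac1{g^{O(1)}E^2}.$$
\end{prop}

For torsion free groups, Hwang and To \cite{HT} bound the volumes of subvarieties from below in terms of the injectivity radius. Passing to a torsion free subgroup of $\Gamma_g$ would cost its index, which is too large for our purpose. We adapt Gromov's proof of the systolic inequality \cite{Gro} instead. We construct a pseudo-metric on $X$ for which the class $\lambda$ comes from the nerve of any covering by small open sets. A subvariety of small volume has such a covering with a nerve of dimension less than $2d$, and this is incompatible with ampleness.

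\section{A pseudo-metric on the Satake compactification}

\begin{Def}
Let $\PPP$ be the quotient by $G$ of the circle bundle of real half lines in $\lambda^{-2}$. It is a compact metrizable space with an action of $S^1$, and $\PPP/S^1=X$. The part over $\AAA_h$ is denoted by $\PPP_h$.
\end{Def}

Thus $\PPP_h$ is the quotient of $\HH_h\times S^1$ by the relation
$$(\tau,z)\sim\big(\gamma\tau,\ z\,|j(\gamma,\tau)|^2j(\gamma,\tau)^{-2}\big),\qquad\gamma\in\Gamma_h,$$
and $S^1$ acts on $z$. If $\tau_\nu$ is standard and $z_\nu\to z$, then $(\tau_\nu,z_\nu)\to(\tau',z)$ in $\PPP$ by 4).

Give $\CC^h$ its standard hermitian form, whose imaginary part is a symplectic form. A lattice in $\CC^h$ is called symplectic if this form is integral and unimodular on it. Every symplectic lattice is unitarily equivalent to some
$$\Lambda_\tau=(\im\tau)^{-1/2}(\ZZ^h+\tau\ZZ^h).$$
The unitary maps $u:\Lambda_\tau\to\Lambda_{\tilde\tau}$ correspond to the $\gamma\in\Gamma_h$ with $\gamma\tau=\tilde\tau$, and $\det u=|j(\gamma,\tau)|/j(\gamma,\tau)$. Hence $\PPP_h$ is the set of pairs $(\Lambda,z)$, with $\Lambda$ symplectic and $z\in S^1$, modulo
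$$(\Lambda,z)\sim(u\Lambda,z\det u^2),\qquad u\in U(h).$$

For $a\in Sp(2h,\RR)$ put $|a|=\log(1+\|a-1\|)$, with the operator norm. Then $|aa'|\leq|a|+|a'|$, $|a^{-1}|=|a|$, and $|uau^{-1}|=|a|$ for unitary $u$. Therefore
$$\delta\big((\Lambda,z),(\Lambda',z')\big)=\inf\Big\{|a|+\Big|\arg\frac{z'}{z\det u^2}\Big|\ :\ \Lambda'=ua\Lambda,\ u\in U(h)\Big\}$$
is an $S^1$-invariant pseudo-metric on $\PPP_h$. Arguments are taken in $(-\pi,\pi]$. We put $\delta=\infty$ between different $\PPP_h$.

The first lemma shows that a point which is almost fixed by a rotation lies close to a point with a true symmetry, unless its lattice has short vectors. The use of Dobrowolski's bound for such a purpose is familiar from the study of arithmetic manifolds, see \cite{Ge}.

\begin{lem}\label{thick}
There is $A_0=g^{O(1)}$ with the following property. Let $h\leq g$, and let $v=(\Lambda,z)\in\PPP_h$ be such that all non-zero vectors of $\Lambda$ have length at least $e^{-2}$. Let $t\in S^1$ and $0<r\leq1/(A_0E)$, and suppose that $\delta(v,tv)\leq r$. Then there is a root of unity $\zeta$ of order at most $E$ such that
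$$|\arg(t/\zeta)|\leq A_0r,\qquad\delta(v,\zeta^jv)\leq A_0r\quad\text{for all }j\in\ZZ.$$
\end{lem}

{\it Proof}: For $h=0$ take $\zeta=1$. Let $N=2h>0$. All smallness conditions on $r$ below hold when $A_0$ is a sufficiently high power of $g$. There is an automorphism $\gamma=ua$ of $\Lambda$ with $u$ unitary and
$$|a|+|\arg(t/\det u^2)|\leq2r.$$
Then $\|\gamma-u\|\leq3r$. We complexify the real linear maps $\gamma$ and $u$ to operators on $\CC^N$.

The eigenvalues of $\gamma$ are non-zero algebraic integers of degree at most $N$, all of whose conjugates have modulus at most $1+3r<1+1/(10N^2)$. By \cite{Do}, such numbers are roots of unity. Their orders are at most $2N^2$, so two different ones have distance at least $N^{-4}$.

Since $u$ is normal, the spectrum of each operator on the segment from $u$ to $\gamma$ lies in the union of the closed discs of radius $3r$ about the eigenvalues of $u$. By continuity, each connected component of this union contains an eigenvalue of $\gamma$. So every eigenvalue of $u$ is within $6Nr\leq N^{-4}/4$ of an eigenvalue of $\gamma$.

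For an eigenvalue $\xi$ of $\gamma$, let $\Pi_\xi(\gamma)$ and $\Pi_\xi(u)$ be the spectral projectors defined by the circle of radius $N^{-4}/2$ about $\xi$. On this circle the resolvent of $u$ has norm at most $4N^4$. Hence $\|\Pi_\xi(\gamma)-\Pi_\xi(u)\|=O(N^4r)$. Put
$$\gamma_0=\sum_\xi\xi\,\Pi_\xi(\gamma),\qquad u_0=\sum_\xi\xi\,\Pi_\xi(u).$$
Then $u_0$ is unitary, $\|u-u_0\|\leq6Nr$, and
\begin{equation}\label{powers}
\|\gamma_0^j-u_0^j\|=O(N^5r)\quad\text{for all }j\in\ZZ.
\end{equation}
In particular $\|\gamma_0^{-1}\gamma-1\|=O(N^5r)$. The operator $\gamma_0$ is the semisimple part of $\gamma$. It is rational in a basis of $\Lambda$, so it has finite order $q\leq E$. It follows that $\gamma^q=(\gamma_0^{-1}\gamma)^q$ and $\|\gamma^q-1\|=O(N^5Er)$.

The euclidean dual of $\Lambda$ is $i\Lambda$. By the transference theorem \cite{Ba}, $\Lambda$ contains $N$ independent vectors of length at most $Ne^2$. Their images under $\gamma^q-1$ are lattice vectors shorter than $e^{-2}$, so they vanish. Thus $\gamma^q=1$ and $\gamma=\gamma_0$.

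By \eqref{powers}, the orbit of the base point of $Sp(2h,\RR)/U(h)$ under the finite group generated by $\gamma$ stays within distance $g^{O(1)}r$ of the base point. So does the circumcentre of the orbit, which is a fixed point. Hence there is $p\in Sp(2h,\RR)$ with $|p|\leq g^{O(1)}r$ such that $u_1=p\gamma p^{-1}$ lies in $U(h)$. We have $\|u_1-u\|\leq g^{O(1)}r$.

Put $\zeta=\det u_1^2$, the determinant being taken on $\CC^h$. Then $\zeta^q=1$ and $|\arg(t/\zeta)|\leq g^{O(1)}r$. As $u_1$ preserves $p\Lambda$, the point $(p\Lambda,z)$ is fixed by $\zeta$. Therefore $\delta(v,\zeta^jv)\leq2|p|$ for all $j$. $\hfill\square$

\medskip
Short vectors will be removed by means of the canonical filtration of Stuhler and Grayson (\cite{St}, \cite{Gra}). Sublattices are always assumed to be primitive. We write $I\vee J$ for the primitive closure of $I+J$, and $I^\perp$ for the symplectic orthogonal of $I$ in $\Lambda$.

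\begin{Def}
Let $v=(\Lambda,z)\in\PPP_h$ and let $I\subset\Lambda$ be isotropic of rank $a$. Choose the representative $(\Lambda,z)$ so that the real span $I_\RR$ is $0\times\RR^a\subset\CC^{h-a}\times\CC^a$. The projection of $I^\perp$ to $\CC^{h-a}$ is a symplectic lattice, which we identify with $I^\perp/I$. We put
$$\red_Iv=(I^\perp/I,z)\in\PPP_{h-a}.$$
\end{Def}

Two such representatives differ by an element of $U(h-a)\times O(a)$, so $\red_Iv$ is well defined. For $s>0$ and any sublattice $I$ put
$$\varphi_s(I)=\log\covol(I)+s\rk I,$$
where $\covol(0)=1$. Only finitely many sublattices have $\varphi_s$ below a given bound. Recall that
\begin{equation}\label{submod}
\covol(I\cap J)\covol(I\vee J)\leq\covol(I)\covol(J),
\end{equation}
and that $\covol(I^\perp)=\covol(I)$ by unimodularity. If $I$ is isotropic, the sublattices of $I^\perp/I$ are the $J/I$ with $I\subset J\subset I^\perp$, and
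\begin{equation}\label{quot}
\varphi_s(J)=\varphi_s(I)+\varphi_s(J/I).
\end{equation}
If $J$ is isotropic too, then $\red_Jv=\red_{J/I}\red_Iv$.

Any $I$ which minimizes $\varphi_s$ is isotropic. Indeed, put $K=I\cap I^\perp$. Then $I\vee I^\perp=K^\perp$, so \eqref{submod} gives $\covol(K)\leq\covol(I)$. Since $s>0$, minimality forces $K=I$.

\begin{Def}
Let $I$ minimize $\varphi_s$ for $v=(\Lambda,z)$. Let $b_s(v)$ be the minimum of $1$ and of the numbers $\varphi_s(J)-\varphi_s(I)$, $J\neq I$. If $b_s(v)>0$, then $I$ is unique, and we put $v_s=\red_Iv$. Finally, let
$$S=\Big\{1+\frac{2i-1}{2g+2}\ :\ i=1,\dots,g+1\Big\}\subset(1,2).$$
\end{Def}

Note that $b_s(tv)=b_s(v)$ and $(tv)_s=tv_s$ for $t\in S^1$.

\begin{lem}\label{HN}
Let $v\in\PPP$.

a) If $b_s(v)>0$, all non-zero vectors of the lattice of $v_s$ have length at least $e^{-s}$.

b) If $0<s'\leq s$ and $b_s(v),b_{s'}(v)>0$, then $b_{s'}(v_s)\geq b_{s'}(v)$ and $(v_s)_{s'}=v_{s'}$.

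c) There is $s\in S$ with $b_s(v)\geq1/(2g+2)$.
\end{lem}

{\it Proof}: Statement a) follows from \eqref{quot}, applied to the $J/I$ of rank one.

For b), let $I,J$ minimize $\varphi_s,\varphi_{s'}$ respectively. By \eqref{submod},
$$\varphi_s(I\cap J)+\varphi_{s'}(I\vee J)\leq\varphi_s(I)+\varphi_{s'}(J).$$
So $I\cap J$ minimizes $\varphi_s$, which gives $I\subset J\subset J^\perp\subset I^\perp$. Now use \eqref{quot}.

For c), the function $s\mapsto\min\varphi_s$ on $(0,\infty)$ is concave and piecewise linear with slopes in $\{0,\dots,g\}$. It has at most $g$ corners. Put $\varepsilon=1/(2g+2)$. For some $s\in S$ there is no corner in $(s-\varepsilon,s+\varepsilon)$, and then a minimizer $I$ of $\varphi_s$ is a minimizer on this whole interval. If $\rk J\neq\rk I$, the difference of the values at $J$ and $I$ is a non-negative affine function on the interval, with non-zero integral slope. Hence $\varphi_s(J)\geq\varphi_s(I)+\varepsilon$. If $J\neq I$ has the same rank as $I$, apply this to $I\cap J$ and $I\vee J$ and use \eqref{submod}. $\hfill\square$

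\begin{Def}
For $v,w\in\PPP$ put
$$D_s(v,w)=|b_s(v)-b_s(w)|+\min\{b_s(v),b_s(w),\delta(v_s,w_s)\},$$
where the minimum is $0$ if $b_s(v)$ or $b_s(w)$ vanishes. Put $D=\max_{s\in S}D_s$.
\end{Def}

Each $D_s$ satisfies the triangle inequality. This is clear if the intermediate point $y$ has $b_s(y)\geq b$, where $b=\min\{b_s(v),b_s(w)\}$. Otherwise, passing through $y$ increases the first term by $2(b-b_s(y))$, and decreases the second by at most $b-b_s(y)$. Thus $D$ is an $S^1$-invariant pseudo-metric on $\PPP$.

\begin{lem}\label{lip}
There is $L=O(g)$, $L\geq1$, such that $D\leq L\delta$ on each $\PPP_h$. Moreover $D$ is continuous on $\PPP\times\PPP$.
\end{lem}

{\it Proof}: Let $v=(\Lambda,z)$ and $w=(a\Lambda,z')$ with $|a|+|\arg(z'/z)|\leq\varepsilon$. Then $|\varphi_s(aJ)-\varphi_s(J)|\leq2g\varepsilon$ for all $J$, so $|b_s(v)-b_s(w)|\leq4g\varepsilon$. If $b_s(v)\leq4g\varepsilon$, then $D_s(v,w)\leq8g\varepsilon$.

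Otherwise $\varepsilon<1/12$, and if $I$ is the minimizer for $v$, then $aI$ is the one for $w$. Let $I_\CC$ be the complex span of $I$. Define a complex linear map $c$ of $\CC^h$ as follows. On $I_\CC$ it is the complex linear extension of $a|_{I_\RR}$. On the hermitian complement of $I_\CC$ it is the orthogonal projection to the hermitian complement of $c(I_\CC)$. Then $c$ is invertible and $\|c-1\|=O(\varepsilon)$. The operator $c^*c$ preserves $I_\CC$, and it even preserves $I_\RR$, because $aI_\RR$ is isotropic. So the unitary map $u=c(c^*c)^{-1/2}$ satisfies $uI_\RR=aI_\RR$ and $\|u-1\|=O(\varepsilon)$.

Now $w=(p\Lambda,z'\det u^{-2})$, where $p=u^{-1}a$ preserves $I_\RR$. The symplectic map induced by $p$ on the real span of $I^\perp/I$ is within $O(\varepsilon)$ of the identity, and carries the lattice of $v_s$ to that of $w_s$. Since $|\arg\det u|=O(g\varepsilon)$, we get $\delta(v_s,w_s)=O(g\varepsilon)$. This proves the first statement.

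For the second, we first show that
\begin{equation}\label{collapse}
D(v,\red_Iv)=0
\end{equation}
if $I$ is isotropic and spanned by vectors $y$ of length at most $e^{-4}$. Let $s\in S$ and $\varphi_s(J)\leq\min\varphi_s+1$. If $y\notin J$, then
$$\varphi_s(J\vee\ZZ y)\leq\varphi_s(J)+\log|y|+s<\min\varphi_s,$$
which is absurd. The symplectic pairing with $y$ is integral on $J$ and has norm at most $|y|$. So if $J\not\subset y^\perp$, then
$$\varphi_s(J\cap y^\perp)\leq\varphi_s(J)+\log|y|-s<\min\varphi_s,$$
which is absurd too. Thus $I\subset J\subset I^\perp$, and \eqref{collapse} follows from \eqref{quot}.

It remains to show that $v_\nu\to v$ implies $D(v_\nu,v)\to0$. Passing to subsequences, we may assume that $v_\nu=(\tau_\nu,z_\nu)$ with $\tau_\nu$ standard and $z_\nu\to z$, so that $v=(\tau',z)$. Let $I_\nu\subset\Lambda_{\tau_\nu}$ be spanned by the last $h-h'$ columns of $(\im\tau_\nu)^{-1/2}$. It is primitive and isotropic, and the lengths of these columns tend to $0$ by 4).

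We have $\red_{I_\nu}v_\nu=(\tau'_\nu,z_\nu)$. Indeed, $I_\nu$ lies in $\RR^h$, so it can be normalized by a real orthogonal map, and the form $(\im\tau_\nu)^{-1}$ induces the form $(\im\tau'_\nu)^{-1}$ on the quotient $\CC^{h'}$ of $\CC^h$. By \eqref{collapse}, for large $\nu$,
$$D(v_\nu,v)\leq L\,\delta\big((\tau'_\nu,z_\nu),(\tau',z)\big),$$
and this tends to $0$. $\hfill\square$

\begin{prop}\label{rigid}
There is $A=g^{O(1)}$, $A\geq1$, with the following property. Let $v\in\PPP$, $t\in S^1$ and $0<r\leq1/(AE)$, and suppose that $D(v,tv)\leq r$. Then there is a root of unity $\zeta$ of order at most $E$ such that
$$|\arg(t/\zeta)|\leq Ar,\qquad D(v,\zeta^jv)\leq Ar\quad\text{for all }j\in\ZZ.$$
\end{prop}

{\it Proof}: Take $A=\max\{LA_0,2g+3\}$. By Lemma \ref{HN}c), the set $S'$ of those $s\in S$ with $b_s(v)>r$ is not empty. Let $s$ be its largest element. Then $D_s(v,tv)\leq r$ gives $\delta(v_s,tv_s)\leq r$. By Lemma \ref{HN}a), we can apply Lemma \ref{thick} to $v_s$. Let $\zeta$ be the resulting root of unity.

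For $s'\in S\setminus S'$ we have $D_{s'}(v,\zeta^jv)\leq b_{s'}(v)\leq r$. For $s'\in S'$, Lemma \ref{HN}b) and Lemma \ref{lip} give
$$D_{s'}(v,\zeta^jv)\leq D_{s'}(v_s,\zeta^jv_s)\leq L\,\delta(v_s,\zeta^jv_s)\leq LA_0r.$$
$\hfill\square$

\section{Proof of Proposition \ref{degree}}

For $x,x'\in X$ let $\bar D(x,x')$ be the minimum of $D(v,v')$ over all lifts $v,v'$ of $x,x'$. This is a continuous pseudo-metric on $X$. Put
$$\kappa=2+\log_2E,\qquad\rho=\frac1{10A^2\kappa E}.$$
Then $3\leq\kappa\leq g^{O(1)}$. For $v\in\PPP$ and $r>0$, let $\Delta(v,r)\subset S^1$ be the finite group generated by all roots of unity $\zeta$ of order at most $E$ such that $D(v,\zeta^jv)\leq r$ for all $j$.

\begin{lem}\label{order}
If $r\leq1/(A\kappa E)$, then $\Delta(v,r)$ has order at most $2E$.
\end{lem}

{\it Proof}: Suppose not. Choose such roots of unity $\zeta_1,\zeta_2,\dots$, each outside the group generated by the previous ones, and stop as soon as they generate a group of order larger than $2E$. The order is at least doubled at each step, so there are at most $\kappa$ steps.

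The resulting group contains an element $t$ with
$$\pi/(2E)\leq\arg t\leq3\pi/(2E).$$
As $t$ is a product of powers of the $\zeta_i$, we have $D(v,tv)\leq\kappa r\leq1/(AE)$. By Proposition \ref{rigid}, $t$ is within angle $1/E$ of a root of unity of order at most $E$. But no such root has its argument in $(0,2\pi/E)$, a contradiction. $\hfill\square$

\begin{lem}\label{nerve}
Let $Z\subset X$ be closed, and let $\{V_\alpha\}$ be a finite covering of $Z$ by non-empty relatively open sets of $\bar D$-diameter less than $\rho$. Then $c_1(\lambda)\in H^2(Z,\RR)$ is the pull-back of a class on the nerve of the covering.
\end{lem}

{\it Proof}: Choose $v_\alpha\in\PPP$ over a point of $V_\alpha$, and let $m_\alpha$ be the order of $\Delta(v_\alpha,5A\rho)$. If $V_\alpha$ meets $V_\beta$, then $v_\alpha$ is within $2\rho$ of a point of the orbit of $v_\beta$. So the groups for $\alpha$ and $\beta$ both lie in $\Delta(v_\alpha,9A\rho)$. By Lemma \ref{order},
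$$m_{\alpha\beta}:={\rm lcm}(m_\alpha,m_\beta)\leq2E.$$

For $w\in\PPP$ over $V_\alpha$, put
$$f_\alpha(w)=\int_{S^1}\max\{0,\,2\rho-D(w,tv_\alpha)\}\;t^{m_\alpha}\,dt,$$
where $dt$ is the Haar measure. This function is continuous, and $f_\alpha(tw)=t^{m_\alpha}f_\alpha(w)$. The weight in the integral is positive on the non-empty open set
$$T(w)=\{t\in S^1: D(w,tv_\alpha)<2\rho\}.$$

Let $w,w'$ lie over $V_\alpha$ with $D(w,w')<\rho$, and let $t,t'\in T(w)\cup T(w')$. Then $D(v_\alpha,(t'/t)v_\alpha)<5\rho$. By Proposition \ref{rigid}, $t'/t$ is within angle $5A\rho$ of $\Delta(v_\alpha,5A\rho)$. So all the $t^{m_\alpha}$ lie in one arc of length at most $5A\rho m_\alpha\leq1/3$. Consequently $f_\alpha$ does not vanish, and $\vartheta_\alpha=(\arg f_\alpha)/m_\alpha$ is a continuous map to $\RR/(2\pi/m_\alpha)\ZZ$. For $w,w'$ as above there is a real number $\varepsilon_\alpha$ with
\begin{equation}\label{osc}
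\vartheta_\alpha(w')=\vartheta_\alpha(w)+\varepsilon_\alpha,\qquad|\varepsilon_\alpha|\leq5A\rho.
\end{equation}

The difference $\vartheta_\alpha-\vartheta_\beta$ is invariant under $S^1$. It defines a continuous map from $V_\alpha\cap V_\beta$ to the circle $\RR/(2\pi/m_{\alpha\beta})\ZZ$, whose length is at least $\pi/E$. Any two points of $V_\alpha\cap V_\beta$ have lifts $w,w'$ with $D(w,w')<\rho$. So by \eqref{osc} the image lies in an arc of length at most $10A\rho\leq1/(3E)$. We lift this arc to $\RR$ and obtain continuous real functions $\theta_{\alpha\beta}=-\theta_{\beta\alpha}$ on $V_\alpha\cap V_\beta$, of oscillation at most $10A\rho$.

Now let $x,x'\in V_\alpha\cap V_\beta\cap V_\gamma$, with lifts $w,w'$ such that $D(w,w')<\rho$. The numbers $\theta_{\alpha\beta}(x')-\theta_{\alpha\beta}(x)$ and $\varepsilon_\alpha-\varepsilon_\beta$ are congruent modulo $2\pi/m_{\alpha\beta}$, and differ by at most $20A\rho<\pi/E$. Hence they are equal. Summing over the three pairs of indices, we see that
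$$c_{\alpha\beta\gamma}=\theta_{\alpha\beta}+\theta_{\beta\gamma}+\theta_{\gamma\alpha}$$
is constant on $V_\alpha\cap V_\beta\cap V_\gamma$, even if this set is disconnected. Thus $(c_{\alpha\beta\gamma})$ is a real cocycle on the nerve.

Let $m$ be a common multiple of the $m_\alpha$ and of the orders of all stabilizers of $S^1$ on $\PPP$. The quotient of $\PPP$ by the $m$-th roots of unity is the circle bundle of the line bundle $\lambda^{-2m}$ on $X$. It is trivialized over $V_\alpha$ by $e^{im\vartheta_\alpha}$, with transition functions $e^{im\theta_{\alpha\beta}}$. Its real Chern class on $Z$ is therefore represented by $\pm\frac m{2\pi}c_{\alpha\beta\gamma}$. $\hfill\square$

\medskip
For a subset $W$ of a metric space, the Hausdorff content $\HC_p(W)$ is the infimum of $\sum r_i^p$ over the coverings of $W$ by balls of radii $r_i$. We use the same notation for pseudo-metrics.

\begin{lem}\label{content}
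Let $Z\subset X$ be an irreducible subvariety of dimension $d>0$. With respect to $\bar D$,
$$\HC_{2d}(Z)\leq(2L)^{2d}\,(\lambda^d\cdot Z).$$
\end{lem}

{\it Proof}: Give each $\HH_h$ the invariant metric with K\"ahler form
$$\omega=-2i\,\partial\bar\partial\log\det\im\tau,$$
which is $|d\tau|^2/(\im\tau)^2$ for $h=1$. If $\tau,\tilde\tau$ have distance $\varepsilon$, then $\Lambda_{\tilde\tau}=ua\Lambda_\tau$, with $u$ unitary and $a$ positive symplectic such that $|a|=\|\log a\|\leq\varepsilon/2$. By Lemma \ref{lip}, the maps $\HH_h\to(X,\bar D)$ are $L$-Lipschitz.

Let $\AAA_h$ contain the generic point of $Z$. Let $Z_0\subset Z\cap\AAA_h$ be a smooth dense Zariski open subset of $Z$ whose preimage in $\HH_h$ is smooth and unramified over $Z_0$. Then $Z_0$ inherits a K\"ahler metric. The set $Z\setminus Z_0$ is the image of analytic subsets of the spaces $\HH_{h'}$ of complex dimension less than $d$, so its content is $0$. As the unit ball of $\RR^{2d}$ has volume $\pi^d/d!$, we get
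$$\HC_{2d}(Z)\leq L^{2d}\,\frac{d!}{\pi^d}\,{\rm vol}(Z_0)=(2L)^{2d}\int_{Z_0}\Big(\frac\omega{4\pi}\Big)^d.$$

It remains to bound the integral by $\lambda^d\cdot Z$. Choose forms $F_0,\dots,F_l$ for $\Gamma_h$, of the same even weight $k$, without common zero on the closure of $\AAA_h$. Let $\eta$ be $1/k$ times the pull-back of the Fubini--Study form by the map which they define, so that $\eta$ represents $c_1(\lambda)$. Put
$$\psi=-\log\det\im\tau-\frac1k\log\sum_i|F_i|^2.$$
This is a function on $\AAA_h$, which tends to $-\infty$ at the boundary by 4). We have $\omega/4\pi=\eta+\frac i{2\pi}\partial\bar\partial\psi$.

Let $\chi$ be a smooth convex non-decreasing function with $\chi(x)=x$ for $x\geq-T$, which is constant for $x\leq-T-1$. The form $\eta+\frac i{2\pi}\partial\bar\partial(\chi\circ\psi)$ is semipositive, and equals $\omega/4\pi$ where $\psi>-T$. The function $\chi\circ\psi$ becomes smooth on a resolution of a component of the preimage of $Z$ at level three. By Stokes' theorem, the $d$-th power of our form has integral $\lambda^d\cdot Z$ over $Z_0$. Now let $T\to\infty$. $\hfill\square$

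\medskip
We now use Nabutovsky's form of the inequality between Urysohn width and volume \cite[Theorem 1.4]{Na}, which builds on \cite{Gu}, \cite{LLNR} and \cite{Pa}. It states that if $W$ is a compact metric space and $8p\HC_p(W)^{1/p}<\rho$, then $W$ has a continuous map to a polyhedron of dimension at most $p-1$ whose fibres have diameter less than $\rho$. By compactness, $W$ then has a finite covering by open sets of diameter less than $\rho$, no $p+1$ of which have a common point.

Let $Z$ be as in Proposition \ref{degree}, and suppose that
$$32\,dL\,(\lambda^d\cdot Z)^{1/2d}<\rho.$$
Let $W$ be the compact metric space obtained from $Z$ by identifying points at $\bar D$-distance $0$. By Lemma \ref{content}, the theorem just quoted applies to $W$ with $p=2d$. Since $\bar D$ is continuous, we obtain an open covering of $Z$ as in Lemma \ref{nerve}, with a nerve of dimension at most $2d-1$. Hence $c_1(\lambda)^d=0$ in $H^{2d}(Z,\RR)$, which contradicts the ampleness of $\lambda$. Therefore
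$$(\lambda^d\cdot Z)^{1/d}\geq\Big(\frac\rho{32nL}\Big)^2=\frac1{(320\,nLA^2\kappa)^2E^2}.$$
$\hfill\square$

\section{Proof of Lemma \ref{free}}

We use the method of Angehrn and Siu \cite{AS}, as extended to singular varieties by Koll\'ar \cite[Theorem 6.4]{Ko} and Fujino \cite[Proposition 2.1]{F1}. Since $\lambda^k$ need not be a line bundle on $X$, we construct the divisor on $X$ and apply the vanishing theorem on $Y$. The two statements we need are the following. Both can be found, in greater generality, in \cite[Proposition 3.1 and Theorem 2.7]{Li}.

\medskip
1) Let $V$ be a projective log canonical variety of dimension $n$, let $x\in V$, and let $N$ be an ample $\QQ$-divisor. Suppose that
$$(N^d\cdot Z)^{1/d}>n(n+1)/2$$
for all irreducible subvarieties $Z\ni x$ of dimension $d>0$. Then there is an effective $\RR$-Cartier divisor $B\sim_\RR cN$, with $0\leq c<1$, such that $(V,B)$ is log canonical near $x$ and $x$ is a log canonical centre.

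\medskip
2) Let $V$ be a projective log canonical variety, $B$ an effective $\RR$-Cartier divisor, and $\mathcal L$ a line bundle such that $\mathcal L-K_V-B$ is ample. Let $W$ be a finite set of points near which $(V,B)$ is log canonical, and each of which is a log canonical centre. Then
$$H^0(V,\mathcal L)\to\bigoplus_{y\in W}\mathcal L_y$$
is surjective. This follows from the vanishing theorem of Ambro and Fujino (\cite{Am}, \cite{F2}), applied to the union of $W$ and the locus where the pair is not log canonical.

\medskip
By Proposition \ref{degree} there is $k_0\leq g^{O(1)}E^2$ such that, for $k\geq k_0$, the divisor $N=(k-g-1)\lambda$ satisfies the hypothesis of 1) at every point $x\in X$. Let $B$ be the resulting divisor for the point $x$.

Since $\pi$ is \'etale in codimension one, $K_Y+\pi^*B=\pi^*(K_X+B)$. By the behaviour of discrepancies under finite maps (\cite[Proposition 5.20]{KM} and its proof), the pair $(Y,\pi^*B)$ is log canonical near $\pi^{-1}(x)$, and some point of $\pi^{-1}(x)$ is a log canonical centre. By $G$-invariance, all of them are. The class
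$$k\lambda-K_Y-\pi^*B\sim_\RR(1-c)(k-g-1)\lambda$$
is ample. So by 2), a section of $\lambda^k$ on $Y$ can take arbitrary values on $\pi^{-1}(x)$.

If $m(x)$ divides $k$, we can prescribe these values to be non-zero and $G$-invariant. The average of such a section over $G$ lies in $M_k(\Gamma_g)$ and does not vanish at $x$. The converse was noted in section 1. $\hfill\square$

\begin{rem}
Let $\sigma_g$ be the least $\sigma$ such that the forms for $\Gamma_g$ of positive weight at most $\sigma$ have no common zero on $X$. The proofs show that $E^{1-o(1)}\leq\sigma_g\leq g^{O(1)}E^2$ as well. We do not know whether $\log w(\Gamma_g)/\sqrt{g\log g}$ converges, nor where in $[\sqrt2,2\sqrt2]$ its limit points lie. If $E^2$ could be replaced by $E$ in Proposition \ref{degree}, the limit would be $\sqrt2$.
\end{rem}

\end{document}
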